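\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm,a4paper]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathcal D}
\newcommand{\Bi}{\dot B^1_{2,\infty}}
\newcommand{\Bq}{\dot B^1_{2,q}}
\newcommand{\jt}{\langle\tau\rangle}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[Global solutions of infinite energy]{Large global solutions of infinite energy for the energy-critical nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
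We study the 3D defocusing quintic Schr\"odinger equation with radial data in the critical Besov space $\dot B^1_{2,\infty}$. We prove that data of any size generate a global solution, provided that all but finitely many dyadic frequency shells carry less than an absolute amount of kinetic energy. In particular, global well-posedness and scattering hold for all radial data in $\dot B^1_{2,q}$, for every $q<\infty$, and in the closure of the Schwartz class in $\dot B^1_{2,\infty}$. The mass and the energy may both be infinite, and the data need not be outgoing or random. The main tool is a regularity criterion whose constants do not depend on the energy.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the defocusing nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
\left\{\begin{aligned}
&i\partial_tu+\Delta u=|u|^4u,\qquad (t,x)\in\R\times\R^3,\\
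&u(0,x)=u_0(x).
\end{aligned}\right.
\end{equation}
Regular solutions conserve the mass $\|u\|_{L^2}^2$ and the energy
\[
E(u)=\frac12\int_{\R^3}|\nabla u|^2\,dx+\frac16\int_{\R^3}|u|^6\,dx.
\]
The equation and the energy are both invariant under the scaling
\begin{equation}\label{scaling}
u(t,x)\mapsto R^{1/2}u(R^2t,Rx),\qquad R>0.
\end{equation}

Let us first recall the finite energy theory. Bourgain \cite{Bo} proved global well-posedness and scattering for radial data in $\dot H^1$; see also Grillakis \cite{Gr}. Tao \cite{Ta} bounded the scattering norm of radial solutions by $C\exp(CE^C)$. Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} removed the symmetry assumption, and higher dimensions were treated in \cite{RV,Vi}.

For infinite energy the picture is far from complete. The equation is ill-posed in $H^s$ for $0<s<1$ \cite{CCT}, and large global solutions in these spaces have been constructed for data with additional structure. One possibility is to randomize the data, as in \cite{BOP,KMV,DLM,SSW}. Another is to take them outgoing, as in the works of Beceanu and Soffer \cite{BS} and of Beceanu, Deng, Soffer and Wu \cite{BDSW}. In this way Bai, Shen and Wu \cite{BSW} proved that \eqref{NLS} scatters forward in time when $u_0$ is the outgoing component of a radial function that is $H^1$ near the origin and $H^s$, $s>\frac56$, elsewhere. In these results the structure improves the linear flow, and the improvement is used to control the energy of the nonlinear remainder.

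There are also critical spaces which contain data of infinite energy and which are preserved by the linear flow, namely the Besov spaces $\Bq$ with $2<q\le\infty$. Following the construction of self-similar solutions by Cazenave and Weissler \cite{CW}, Planchon \cite{Pl1,Pl2} proved global existence for small data in $\Bi$. This raises the question whether the large data theory extends to these spaces. For the 2D Navier--Stokes equations, where the energy is also critical, Gallagher and Planchon \cite{GP} proved such an extension. For the energy-critical wave equation, Germain \cite{Ge} constructed classes of large solutions with infinite energy. For \eqref{NLS} we know of no large data result of this kind in the literature. The recent results on neighbouring powers, global well-posedness of the cubic equation in $H^s$ for $s>\frac12$ \cite{SZ} and blowup for a supercritical power \cite{BCGS}, do not address the question.

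\subsection{Main result}
We answer the question for radial data, in the whole Besov scale. Let $P_N$, $N\in2^{\mathbb Z}$, be the Littlewood--Paley projections.

\begin{definition}[Critical Besov spaces]
For $1\le q\le\infty$, $\Bq$ is the space of tempered distributions $f=\sum_NP_Nf$ with
\[
\|f\|_{\Bq}=\big\|\big(N\|P_Nf\|_{L^2}\big)_N\big\|_{\ell^q}<\infty.
\]
We write $\dot B^1_{2,c_0}$ for the closure of the Schwartz class in $\Bi$. It consists of those $f$ for which $N\|P_Nf\|_{L^2}\to0$ as $N\to0$ and as $N\to\infty$.
\end{definition}

Thus $\dot B^1_{2,2}=\dot H^1$. A radial function in $\Bi$ is $O(|x|^{-1/2})$, so its fifth power belongs to $L^1+L^2$. This justifies the next definition.

\begin{definition}[Solutions]
A radial solution of \eqref{NLS} on an interval $I\ni0$ is a radial function $u\in L^\infty_{\rm loc}(I;\Bi)$ such that, in the sense of distributions,
\[
u(t)=e^{it\Delta}u_0-i\int_0^te^{i(t-s)\Delta}(|u|^4u)(s)\,ds,\qquad t\in I.
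\]
\end{definition}

\begin{thm}\label{main}
There are absolute constants $\eps_*,\eta>0$ with the following property. Let $u_0\in\Bi$ be radial, and suppose that
\begin{equation}\label{tails}
\limsup_{N\to0}N\|P_Nu_0\|_{L^2}<\eps_*,\qquad \limsup_{N\to\infty}N\|P_Nu_0\|_{L^2}<\eps_*.
\end{equation}
\begin{enumerate}
\item[(i)] The equation \eqref{NLS} has a radial solution $u\in L^\infty(\R;\Bi)$ such that $\|u(t)-u(s)\|_{L^2}\le C(u_0)|t-s|^{1/2}$ and, for some $\lambda>0$,
\begin{equation}\label{class}
|u(t,x)|\le\eta|x|^{-1/2}\qquad\text{for }|x|\le\lambda.
\end{equation}
On any interval containing $0$, it is the only radial solution that satisfies \eqref{class} for some $\lambda>0$.
\item[(ii)] There are $u_\pm\in\Bi$ such that $\|P_N(u(t)-e^{it\Delta}u_\pm)\|_{L^2}\to0$ as $t\to\pm\infty$, for every $N$.
\item[(iii)] Let $X=\Bq$ with $1\le q<\infty$, or $X=\dot B^1_{2,c_0}$. Every radial $u_0\in X$ satisfies \eqref{tails}. For such data, $u$ is the unique radial solution in $C(\R;X)$, it is bounded in $X$, and it depends continuously on $u_0\in X$, locally uniformly in time. Moreover $u_\pm\in X$ and
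\[
\lim_{t\to\pm\infty}\|u(t)-e^{it\Delta}u_\pm\|_X=0.
\]
\end{enumerate}
\end{thm}

\begin{remark}
\begin{enumerate}
\item Condition \eqref{tails} holds if $u_0=f+g$ with $f\in\dot H^1$ and $\|g\|_{\Bi}<\eps_*$. The point is that $\eps_*$ does not depend on $f$. A perturbation argument would require $g$ to be small in terms of $f$, and this is not enough for (iii) when $q>2$.
\item Part (iii) applies to $u_0=\mu|x|^{-1/2}(2+\log^2|x|)^{-\theta}$ for all $\mu\in\mathbb C$ and $\theta>0$. If $\mu\ne0$ and $\theta\le\frac1{12}$, then the mass, the kinetic energy and the potential energy are all infinite. By H\"older's inequality, (iii) also applies to all radial data with $|\xi|^{5/2-3/p}\widehat{u_0}\in L^p$ for some $2\le p<\infty$. Parts (i) and (ii) allow one to add a small multiple of $|x|^{-1/2}$ to any of these.
\item The data in \cite{BSW} are rougher away from the origin, but they are outgoing and the result holds in one time direction. Neither theorem contains the other.
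\item Our bounds depend on the profile of $u_0$ and not only on its norm. Radial symmetry is essential to the proof. We do not treat non-radial data, or data in $\Bi$ that violate \eqref{tails}.
\end{enumerate}
\end{remark}

\subsection{The key ingredients in the proofs}
A solution that concentrates through $L$ dyadic scales can collect energy of order $\eps_*^2L$ from the data. We show that it must leave behind energy of order at least $L$, with an absolute constant. Counting the energy left at each scale goes back to \cite{Bo,Ta}, and gaps in frequency are used in \cite{CKSTT}. In those arguments the amount per scale decreases with the total energy. Here the total energy grows with $L$, so we need estimates that do not involve it.

$\bullet$ \textit{A mass estimate independent of the energy.} Away from the origin, $ru$ solves a one-dimensional quintic equation, which is mass-critical. Hence small mass gives small Strichartz norms there, whatever happens near the origin. It follows that the high frequencies, however energetic, cannot move the low frequencies much over the natural time scale (Lemma \ref{mass}).

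$\bullet$ \textit{A regularity criterion.} Suppose that $u(0)$ and $u(T)$ have little energy near frequency one. Outside a cone we recover the incoming waves from time $0$ and the outgoing waves from time $T$. This use of Duhamel's formula is modelled on Killip, Tao and Visan \cite{KTV}; see also \cite{BDSW}. A local virial identity then gives a time at which the energy near the origin is small. From that time on, a small data argument applies in a norm that is weak on outgoing waves (Proposition \ref{criterion}).

$\bullet$ \textit{A priori estimate.} To bound the energy that the solution can collect, we prove that the energy of a short time average of $u$ is almost conserved. This is a version of the $I$-method \cite{Imethod}, with a commutator estimate in the spirit of Constantin, E and Titi \cite{CET}. The pigeonhole principle then provides scales at which the criterion applies.

\medskip
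Section 2 fixes the notation and collects standard estimates. Section 3 reduces Theorem \ref{main} to an a priori estimate for smooth solutions. Section 4 contains the linear estimates, Section 5 the regularity criterion, and Section 6 the proof of the a priori estimate.

\section{Preliminary}

\subsection{Notations}
Constants are absolute unless a subscript indicates otherwise. We fix
\[
\sigma=\tfrac1{100},\qquad\beta=\tfrac{11}{20},
\]
and three small absolute constants $1\gg\eta\gg\eps\gg\eps_*$, chosen in this order. Implicit constants without a subscript do not depend on these three.

All functions on $\R^3$ are radial. We write $r=|x|$, $\|\cdot\|_p=\|\cdot\|_{L^p}$ and $F(u)=|u|^4u$. The operator $P_{\le a}$, $a>0$, has symbol $\varphi(|\xi|/a)$, where $\varphi$ is smooth, nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We set $P_{>a}=1-P_{\le a}$ and $P_N=P_{\le N}-P_{\le N/2}$.

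For a time interval $I$ with left endpoint $t_0$, and for $h>0$, put
\[
\D g(t)=\int_{t_0}^te^{i(t-s)\Delta}g(s)\,ds,\qquad u^h(t)=u(t+h)-u(t).
\]
A norm of $u^h$ or of $\D(g^h)$ over $I$ is taken over those $t$ for which $t,t+h\in I$. We use the spaces
\[
\|w\|_{K(I)}=\|w\|_{L^\infty_tL^2_x}+\|r^{-1}w\|_{L^2_tL^2_x},\qquad K'(I)=L^1_tL^2_x+r^{-1}L^2_tL^2_x.
\]

To a radial function $u$ we associate the odd function $U(r)=ru(|r|)$ on $\R$. Then $\|u\|_{L^2(\R^3)}^2=2\pi\|U\|_{L^2(\R)}^2$, and the map $u\mapsto U$ commutes with Fourier multipliers depending on $|\xi|$. Equation \eqref{NLS} becomes
\begin{equation}\label{1D}
i\partial_tU+\partial_r^2U=G,\qquad G=r^{-4}|U|^4U.
\end{equation}
Norms of functions on the line are taken with respect to $dr$. On the line, $P_N^\pm$ is the part of $P_N$ supported in $\pm\xi>0$. We let $\widetilde P_N^\pm$ be a similar multiplier, supported in $N/4\le\pm\xi\le4N$, with $\widetilde P_N^\pm P_N^\pm=P_N^\pm$. Finally $\delta_yY(r)=Y(r+y)-Y(r)$.

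\subsection{Basic lemmas}
We start with the finite energy theory.

\begin{lem}[\cite{Bo}]
If $u_0\in\bigcap_kH^k$ is radial, then \eqref{NLS} has a unique global solution in $\bigcap_kC(\R;H^k)$. It is radial, and it conserves mass and energy.
\end{lem}

We call these solutions \emph{smooth}. Next come the smoothing and Strichartz estimates; see \cite{KY,KT,KPV}.

\begin{lem}\label{smoothing}
On $\R^3$,
\begin{gather}
\|e^{it\Delta}f\|_{K(\R)}\lesssim\|f\|_2,\qquad\|\D g\|_{K(I)}\lesssim\|g\|_{K'(I)},\label{Kato}\\
\|\langle x\rangle^{-1}|\nabla|^{1/2}e^{it\Delta}f\|_{L^2_tL^2_x}\lesssim\|f\|_2.\label{locsm}
\end{gather}
On $\R$,
\begin{equation}\label{Str1}
\|e^{it\partial_r^2}Y\|_{L^4_tL^\infty_r}+\||\partial_r|^{1/2}e^{it\partial_r^2}Y\|_{L^\infty_rL^2_t}\lesssim\|Y\|_2.
\end{equation}
\end{lem}

Suppose that $w\in C(I;H^1)$ and $|i\partial_tw+\Delta w|\lesssim(\eta^4r^{-2}+a(t))|w|+|g|$. Subdividing $I$ according to $\int a$, using \eqref{Kato} and absorbing the small terms, we obtain
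\begin{equation}\label{potential}
\|w\|_{K(I)}\lesssim e^{C\|a\|_{L^1(I)}}\big(\|w(t_0)\|_2+\|g\|_{K'(I)}\big).
\end{equation}

We measure the size of $f$ at the length scale $R>0$ by a frequency envelope in the sense of Tao \cite{Tenv}:
\[
c(f;R)=\sup_N\ \min\big(NR,(NR)^{-1}\big)^\sigma N\|P_Nf\|_2.
\]
It is invariant under $e^{it\Delta}$, and it satisfies
\begin{equation}\label{slow}
c(f;R')\le\max(R/R',R'/R)^\sigma c(f;R),\qquad\|(c(f;2^k))_k\|_{\ell^q}\sim\|f\|_{\Bq}.
\end{equation}

\begin{lem}\label{envelope}
Let $f\in\Bi$ be radial and $\phi=P_{\le1/R}f$. Then
\begin{gather}
R^{-1}\|f-\phi\|_2+R\|\Delta\phi\|_2+R^{\frac15}\|\phi\|_{10}+R^{\frac12}\|\phi\|_\infty+R^{\frac32}\|\nabla\phi\|_\infty\lesssim c(f;R),\label{split}\\
|f(x)|\lesssim c(f;r)r^{-1/2},\qquad\|(e^{ih\Delta}-1)f\|_2\lesssim h^{1/2}c(f;h^{1/2}).\label{radial}
\end{gather}
Moreover, for any $a>0$,
\begin{equation}\label{source}
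|g|\le r^{-5/2}\max(ar,(ar)^{-1})^\sigma\quad\Longrightarrow\quad\|P_{\le a}g\|_2\lesssim a.
\end{equation}
\end{lem}

\begin{proof}
Bernstein's inequalities on $\R^3$ and on $\R$ give
\[
|P_Nf(x)|\lesssim\min(N^{3/2},N^{1/2}r^{-1})\|P_Nf\|_2.
\]
Both \eqref{split} and \eqref{radial} follow from this and Bernstein's inequality by summing geometric series. For \eqref{source}, note that $\|g\|_{L^1(r\le1/a)}\lesssim a^{-1/2}$ and $\|g\|_{L^2(r\ge1/a)}\lesssim a$.
\end{proof}

We shall pass between regularity in time and in space through the identity
\begin{equation}\label{step}
u^h(t)=(e^{ih\Delta}-1)u(t)-i\int_t^{t+h}e^{i(t+h-s)\Delta}F(u(s))\,ds.
\end{equation}
If $h=N^{-2}$, then $|e^{-ih|\xi|^2}-1|\gtrsim1$ on the support of $P_N$, so
\begin{equation}\label{timetospace}
\|P_Nu(t)\|_2\lesssim\|u^h(t)\|_2+\int_t^{t+h}\|P_NF(u(s))\|_2\,ds,\qquad h=N^{-2}.
\end{equation}
Conversely, let $A\ge1$. Using \eqref{step}, \eqref{radial} and \eqref{source} for the frequencies below $h^{-1/2}$, and \eqref{split} for the others, we see that
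\begin{equation}\label{spacetotime}
\|u\|_{L^\infty(I;\Bi)}\le A\quad\Longrightarrow\quad\|u^h\|_{L^\infty(I;L^2)}\lesssim A^5h^{1/2}.
\end{equation}

The last lemma says that waves on the line are negligible behind their front.

\begin{lem}\label{kernel}
Let $m$ be supported in one of the intervals $N/4\le\pm\xi\le4N$, with $|m^{(j)}|\lesssim_jN^{-j}$. Let $k_s$ be the convolution kernel of $e^{is\partial_r^2}m(-i\partial_r)$. Suppose that either $s\xi\ge0$ on the support of $m$ and $z\le N|s|/4$, or $s\xi\le0$ there and $z\ge-N|s|/4$. Then
\[
|\partial_z^jk_s(z)|\lesssim_{j,M}N^{1+j}(1+N|z|+N^2|s|)^{-M}.
\]
\end{lem}

\begin{proof}
The derivative of the phase $z\xi-s\xi^2$ has size $\gtrsim|z|+N|s|$ on the support of $m$. Integrate by parts.
\end{proof}

\section{Framework of the proof}

\subsection{Reduction to an a priori estimate}
Let $B\ge2$. We call a radial function $u_0$ \emph{$B$-admissible} if
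\begin{enumerate}
\item[(A1)] $\|u_0\|_{\Bi}\le B$;
\item[(A2)] $c(u_0;R)\le\eps_*$ for $R\le B^{-1}$ and for $R\ge B$;
\item[(A3)] $N\|e^{it\partial_r^2}P_N^-U_0\|_{L^2(r\ge B)}\le\eps_*$ for all $N$ and all $t\ge0$.
\end{enumerate}
The last condition says that no large incoming wave starts beyond the radius $B$.

\begin{lem}\label{admissible}
Let $u_0$ be as in Theorem \ref{main}. There are $B$ and $\kappa>0$ such that, for every radial $f$ with $\|f-u_0\|_{\Bi}\le\kappa$, the function $(P_{\le n}-P_{\le1/n})f$ is $B$-admissible for all large $n$.
\end{lem}

\begin{proof}
Choose $\kappa>0$ and a finite set $\mathcal N$ such that $N\|P_Nu_0\|_2\le\eps_*-2\kappa$ for $N\notin\mathcal N$. For large $n$, the truncation $f_n$ satisfies $N\|P_Nf_n\|_2\le\eps_*$ for $N\notin\mathcal N$, and $N\|P_N(f_n-u_0)\|_2\le\kappa$ for $N\in\mathcal N$. This gives (A1) and (A2) for large $B$, and (A3) for $N\notin\mathcal N$.

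For $N\in\mathcal N$ put $Y=P_N^-U_0$ and write $Y=\widetilde P_N^-(\one_{r\le B/2}Y)+\widetilde P_N^-(\one_{r>B/2}Y)$. Lemma \ref{kernel}, applied to the first term, shows that $\sup_{t\ge0}\|e^{it\partial_r^2}Y\|_{L^2(r\ge B)}\to0$ as $B\to\infty$. Since $\kappa\le\eps_*/2$, (A3) follows.
\end{proof}

The following a priori estimate is proved in Section 6.

\begin{prop}\label{apriori}
For every $B$ there is an integer $L=L(B)$, with $2^L\ge B$, such that every smooth solution with $B$-admissible data satisfies, for $t\ge0$,
\begin{enumerate}
\item[(H1)] $\|u(t)\|_{\Bi}\le L$ if $t\le4^L$;
\item[(H2)] $|u(t,x)|\le\eta r^{-1/2}$ if $r\le2^{-L}$ or $t\ge4^L$.
\end{enumerate}
\end{prop}

\subsection{Proof of Theorem \ref{main}, assuming (H1) and (H2)}
We also use Lemma \ref{mass} below, whose proof does not depend on this section. By time reversal it suffices to consider $t\ge0$.

\textit{Step 1: uniform bounds.} Let $u$ be a smooth solution with $B$-admissible data. By (H1), (H2) and \eqref{radial},
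\begin{equation}\label{Vbound}
|u|^4\le\eta^4r^{-2}+C_B\one_{t\le4^L},\qquad|u|\lesssim_Br^{-1/2}.
\end{equation}
We have $\|u^h(0)\|_2\lesssim_Bh^{1/2}c(u_0;h^{1/2})$ for all $h>0$. Indeed, if $c(u_0;h^{1/2})\le\eps$, this follows from Lemma \ref{mass}. Otherwise $h\le B^2\le4^L$ by (A2), and it follows from (H1) and \eqref{spacetotime}. Applying \eqref{potential} to $u^h$, we get
\begin{equation}\label{uh}
\|u^h\|_{K(\R^+)}\lesssim_Bh^{1/2}c(u_0;h^{1/2}).
\end{equation}

Let $\gamma(R)=\sup_{t\ge0}c(u(t);R)$, which is finite by conservation of energy. On the set described in (H2), $|F(u)|\lesssim\eta^4\gamma(r)r^{-5/2}$. The rest of $F(u)$ vanishes for $t\ge4^L$ and is bounded by $C_B$ in $L^2$. Hence \eqref{timetospace}, \eqref{uh} and \eqref{source} give
\[
N\|P_Nu(t)\|_2\le C_B\big(c(u_0;N^{-1})+\min(N,N^{-1})\big)+C\eta^4\gamma(N^{-1}).
\]
We take envelopes, use \eqref{slow}, and absorb the last term. This yields
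\begin{equation}\label{uniform}
\sup_{t\ge0}c(u(t);R)\lesssim_Bc(u_0;R)+\min(R,R^{-1})^\sigma.
\end{equation}

\textit{Step 2: existence.} Let $u,u'$ be two solutions as in Step 1, and put
\[
\delta=\sum_N\min(1,N^{3/2})\|P_N(u_0-u_0')\|_2,\qquad z=e^{it\Delta}P_{\le1}(u_0-u_0').
\]
Then $|z|\lesssim\delta$. The function $w=u-u'-z$ satisfies $\|w(0)\|_2\lesssim\delta$ and, by \eqref{Vbound},
\[
|i\partial_tw+\Delta w|\lesssim(\eta^4r^{-2}+C_B)|w|+C_B\delta r^{-2}.
\]
Since $r^{-2}\in K'([0,T])$ for finite $T$, \eqref{potential} gives $\|w\|_{K([0,T])}\lesssim_{B,T}\delta$. Thus, for $t\le T$,
\begin{equation}\label{Lip}
\|u(t)-u'(t)\|_{L^2+L^\infty}\lesssim_{B,T}\delta,\qquad\|P_N(u(t)-u'(t))\|_2\lesssim_{B,T,N}\delta.
\end{equation}

Now let $u_0$ satisfy \eqref{tails}, and let $u_n$ be the smooth solution with data $(P_{\le n}-P_{\le1/n})u_0$. By Lemma \ref{admissible} and \eqref{Lip}, $u_n$ converges in $C([0,T];L^2+L^\infty)$ for every $T$. Call the limit $u$. Since $|F(u_n)|\lesssim_Br^{-5/2}$, we may pass to the limit in Duhamel's formula. The bounds (H2), \eqref{Vbound}, \eqref{uh} and \eqref{uniform} pass to the limit too. So does \eqref{Lip}, for data within distance $\kappa$ of $u_0$ in $\Bi$. This proves the existence statement in (i).

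\textit{Step 3: uniqueness.} Let $u,u'$ be radial solutions on $[0,T]$ with the same data, both satisfying \eqref{class}. Put $g=\one_{[0,T]}(F(u)-F(u'))$ and $w=-i\D g$ on $\R^+$, so that $w=u-u'$ on $[0,T]$. Let $\mu>0$ and $\Im\omega=\mu$. The transform $\widehat w(\omega)=\int_0^\infty e^{i\omega t}w\,dt$ equals $(\omega+\Delta)^{-1}\widehat g(\omega)$. That is,
\[
r\widehat w(\omega,r)=-\int_0^\infty\frac{e^{ik(r+r')}-e^{ik|r-r'|}}{2ik}\,r'\widehat g(\omega,r')\,dr',\qquad k^2=\omega,\quad\Im k>0.
\]
The kernel is bounded by $\min(r,r',\mu^{-1/2})$. Let $m$ be the essential supremum over $r$ of $r^{1/2}\|e^{-\mu t}w(t,r)\|_{L^2(0,T)}$. It is finite by \eqref{radial}. We have $|g|\lesssim\eta^4r^{-2}|w|$ for $r\le\lambda$, and $|g|\le A r^{-2}|w|$ everywhere, for some $A$. By Plancherel's theorem in $\Re\omega$ and Minkowski's inequality,
\begin{align*}
m&\lesssim m\sup_{r>0}r^{-\frac12}\Big(\eta^4\int_0^\infty\min(r,r')r'^{-\frac32}\,dr'+A\min(r,\mu^{-\frac12})\int_\lambda^\infty r'^{-\frac32}\,dr'\Big)\\
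&\lesssim(\eta^4+A\mu^{-1/4}\lambda^{-1/2})m.
\end{align*}
Taking $\mu$ large gives $m=0$.

\textit{Step 4: scattering at each frequency.} We first show that $u(t)\to0$ in $L^2_{\rm loc}$ as $t\to\infty$. Let $t_n\to\infty$. By \eqref{uh}, \eqref{uniform} and the Arzel\`a--Ascoli theorem, a subsequence of $u(t_n+\cdot)$ converges in $C([0,1];L^2_{\rm loc})$. The limit $v$ does not depend on $t$, because $r^{-1}u^h\in L^2(\R^+\times\R^3)$ for every $h$. Hence $\Delta v=F(v)$, and $|v|\le\eta r^{-1/2}$ by (H2). By Liouville's theorem, $v=-(4\pi r)^{-1}*F(v)$. As $r^{-1}*r^{-5/2}=Cr^{-1/2}$, we get $\|r^{1/2}v\|_\infty\lesssim\eta^4\|r^{1/2}v\|_\infty$, so $v=0$.

By dominated convergence, $F(u(t))\to0$ in $L^1+L^2$, and so $\|P_NF(u(t))\|_2\to0$. By \eqref{Vbound} and \eqref{uh}, $F(u)^h\in K'(\R^+)$. Therefore $e^{-it\Delta}u^h(t)$ converges in $L^2$, by \eqref{Kato}. Taking $h=N^{-2}$ in \eqref{step}, we conclude that $e^{-it\Delta}P_Nu(t)$ converges in $L^2$. Together with \eqref{uniform}, this proves (ii).

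\textit{Step 5: the space $X$.} Let $u_0\in X$. By \eqref{uniform} and \eqref{slow}, the frequencies outside $[n^{-1},n]$ contribute $o(1)$ to $\|u(t)\|_X$ as $n\to\infty$. This holds uniformly in $t$, and uniformly for data in a compact subset of $X$ within distance $\kappa$ of $u_0$. For each fixed frequency, continuity in time, continuous dependence and scattering follow from \eqref{uh}, \eqref{Lip} and (ii), respectively. Hence they hold in $X$.

Finally, if $u'\in C([0,T];X)$ is a radial solution, then its orbit is compact. So $c(u'(t);r)\to0$ as $r\to0$, uniformly in $t$. By \eqref{radial}, $u'$ satisfies \eqref{class}, and Step 3 gives $u'=u$. \qed

\section{Linear estimates}

\subsection{One-sided estimates on the line}
In this subsection $Y,H\in\bigcap_kC_tH^k(\R)$ and
\[
i\partial_tY+\partial_r^2Y=H.
\]
We estimate $Y$ to the right of a curve, without using $H$ to the left of it.

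\begin{lem}\label{oneside}
If $a\in\R$, $d>0$ and $|J|\le100d^2$, then
\[
\|Y\|_{L^4(J;L^\infty(r\ge a+d))}\lesssim\|Y\|_{L^\infty(J;L^2(r\ge a))}+\|H\|_{L^1(J;L^2(r\ge a))}.
\]
\end{lem}

\begin{proof}
By translation and scaling, let $a=0$ and $d=1$. Let $\chi$ be smooth, with $\chi=0$ for $r\le\frac14$ and $\chi=1$ for $r\ge\frac12$. Then
\[
(i\partial_t+\partial_r^2)(\chi Y)=\chi H+S,\qquad S=2\partial_r(\chi'Y)-\chi''Y.
\]
We bound $P_{\le1}(\chi Y)$ by Bernstein's inequality. For $\sum_{N\ge2}P_N^-(\chi Y)$ we use Duhamel's formula from the left endpoint of $J$, and for $\sum_{N\ge2}P_N^+(\chi Y)$ from the right endpoint. The data and $\chi H$ are controlled by \eqref{Str1}. In both cases the waves generated by $S$ move to the left, and $S$ is supported in $[\frac14,\frac12]$. By Lemma \ref{kernel}, their contribution at frequency $N$ is $O(N^{-1}\|Y\|_{L^\infty_tL^2(r\ge0)})$, pointwise on $r\ge1$. Sum over $N$.
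\end{proof}

\begin{lem}\label{twopoint}
Let $t\in[0,T]$, $a\in\R$, $0<d\le1$, $\nu\ge1$, and
\[
\Sigma=\{(t',r):0\le t'\le T,\ r\ge a+\nu|t-t'|\}.
\]
Let $\Pi_\pm$ have symbols $m_\pm$ supported in $\pm\xi\ge8\nu$, with $|m_\pm^{(j)}(\xi)|\lesssim_j|\xi|^{-j}$. Then
\begin{multline*}
\big\|\Pi_-\big(Y(t)-e^{it\partial_r^2}Y(0)\big)\big\|_{L^2(r\ge a+d)}+\big\|\Pi_+\big(Y(t)-e^{i(t-T)\partial_r^2}Y(T)\big)\big\|_{L^2(r\ge a+d)}\\
\lesssim\|\one_\Sigma H\|_{L^1_tL^2_r}+\nu^{-1}d^{-10}\sup_{0\le t'\le T}\frac{\|Y(t')\|_{H^{-1}}}{1+|t-t'|}.
\end{multline*}
\end{lem}

\begin{proof}
We estimate the first term; the second is treated in the same way on $[t,T]$. Let $g$ be supported in $r\ge a+d$, with $\|g\|_2=1$. For $0\le t'\le t$ put $s=t-t'$ and $z(t')=e^{-is\partial_r^2}\Pi_-^*g$. This wave moves to the right as $s$ increases, and it involves only frequencies $N\ge4\nu$.

Let $\Omega_s=\{r\le a+d/2+\nu s\}$. If $r\in\Omega_s$ and $r'\ge a+d$, then $r-r'\le Ns/4-d/2$. In particular $|r-r'|+Ns\ge d/2$. By Lemma \ref{kernel} and Young's inequality,
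\[
\|z(t')\|_{H^2(\Omega_s)}\lesssim\sum_{N\ge4\nu}N^2(1+Nd+N^2s)^{-9}\lesssim\nu^{-2}d^{-6}(1+s)^{-3}.
\]
Let $\chi(t',r)=\chi_0((r-a-\nu s)/d)$, where $\chi_0$ is smooth, $\chi_0=0$ on $(-\infty,0]$ and $\chi_0=1$ on $[\frac14,\infty)$. Then $\chi$ is supported in $\Sigma$, and
\[
\|(1-\chi)z\|_{H^1}+\|(i\partial_{t'}+\partial_r^2)(\chi z)\|_{H^1}\lesssim\nu^{-1}d^{-10}(1+s)^{-3}.
\]
We have
\[
\Big|\frac d{dt'}\langle Y,\chi z\rangle\Big|\le|\langle H,\chi z\rangle|+|\langle Y,(i\partial_{t'}+\partial_r^2)(\chi z)\rangle|.
\]
Integrate over $[0,t]$ and remove $\chi$ at the two endpoints. This bounds
\[
\langle Y(t),z(t)\rangle-\langle Y(0),z(0)\rangle=\big\langle\Pi_-(Y(t)-e^{it\partial_r^2}Y(0)),g\big\rangle
\]
by the required quantity.
\end{proof}

\subsection{A weak critical norm}
For $0<\Lambda\le\infty$ define
\[
\|u\|_{Z_\Lambda(I)}=\|r^{1/2}u\|_{L^\infty(I\times\{r<\Lambda\})}+\sup_{0<h<|I|}h^{-1/2}\|r^{-1}u^h\|_{L^2(I\times\{r<\Lambda\})},
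\]
and let $Z=Z_\infty$. By \eqref{radial} and \eqref{Kato},
\begin{equation}\label{Zfree}
\|e^{it\Delta}f\|_{Z(\R)}\lesssim\|f\|_{\Bi}.
\end{equation}
For outgoing waves we gain half a derivative.

\begin{lem}\label{outgoing}
Let $N\ge1$, let $Y\in L^2(\R)$ be supported in $[7,\infty)$, and put $Y_1=\widetilde P_N^+Y$. Define $f$ by $rf=Y_1(r)-Y_1(-r)$. Then $\|e^{it\Delta}f\|_{Z(\R^+)}\lesssim N^{1/2}\|Y\|_2$.
\end{lem}

\begin{proof}
Let $\|Y\|_2=1$, $z=e^{it\Delta}f$ and $\ell=1+Nt/4$. For $|r|\le\ell$, Lemma \ref{kernel} gives $|\partial_re^{it\partial_r^2}Y_1|\lesssim N^{3/2}(N\ell)^{-2}$. Hence $|z|\lesssim\ell^{-2}$ for $r\le\ell$. For $r\ge\ell$ we use $\|z(t)\|_2\lesssim1$ and $r|z|\lesssim N^{1/2}$. We obtain $r^{1/2}|z|\lesssim N^{1/2}$ and $\|r^{-1}z(t)\|_2\lesssim\ell^{-1}$, so that $\|r^{-1}z\|_{L^2_tL^2_x}\lesssim N^{-1/2}$. The same argument applies to $N^{-2}\partial_tz$. Therefore
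\[
\|r^{-1}z^h\|_{L^2_tL^2_x}\lesssim N^{-1/2}\min(1,hN^2)\le N^{1/2}h^{1/2}.\qedhere
\]
\end{proof}

\begin{lem}\label{Duhamel}
Let $I$ be a compact interval, let $g$ be radial, and let $m>0$.
\begin{enumerate}
\item[(a)] Suppose that $\|P_{\le a}g\|_{L^\infty_tL^2_x}\le m(a+|I|^{-1/2})$ for all $a>0$, and $\|\D(g^h)\|_{K(I)}\le mh^{1/2}$ for all $h<|I|$. Then $\|\D g\|_{Z(I)}\lesssim m$.
\item[(b)] Let $h\le1$. If $\|g\|_{L^\infty_tL^2_x}\le m$ and $\|\langle x\rangle g^h\|_{L^\infty_tL^2_x}\le mh^{0.49}$, then
\[
\|\D(g^h)\|_{K(I)}\lesssim(1+|I|)^2mh^{0.51}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $I=[0,T]$. We have the two identities
\begin{align}
(\D g)^h(t)&=\D(g^h)(t)+e^{it\Delta}\D g(h),\label{I1}\\
(\D g)^h(t)&=(e^{ih\Delta}-1)\D g(t)+\int_t^{t+h}e^{i(t+h-s)\Delta}g(s)\,ds.\label{I2}
\end{align}

(a) The integral of $\|P_Ng\|_2$ over a subinterval of $I$ of length at most $N^{-2}$ is $O(m/N)$. We claim that $\|P_N\D g(t)\|_2\lesssim m/N$ on $I$. This is now clear if $N^{-2}\ge T$. Otherwise take $h=N^{-2}$. Comparing \eqref{I1} and \eqref{I2} proves the claim for $t\le T-h$, and the last subinterval adds $O(m/N)$.

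By \eqref{radial}, the claim gives $r^{1/2}|\D g|\lesssim m$. It also gives $\|\D g(h)\|_2\lesssim mh^{1/2}$ for $h<T$, if we use the first hypothesis for the frequencies below $h^{-1/2}$. Now apply \eqref{I1} and \eqref{Kato}.

(b) Let $a=h^{-1/10}$. By \eqref{locsm} and conservation of the $L^2$ norm,
\[
\|\langle x\rangle^{-1}e^{it\Delta}P_{>a}f\|_{L^4_tL^2_x}\lesssim a^{-1/4}\|f\|_2.
\]
By duality, \eqref{Kato} and the Christ--Kiselev lemma \cite{CK}, which applies because $\frac43<2$,
\[
\|\D(P_{>a}g^h)\|_K\lesssim a^{-1/4}\|\langle x\rangle g^h\|_{L^{4/3}_tL^2_x}\le T^{3/4}mh^{0.515}.
\]
By \eqref{I1} and \eqref{I2}, $\|\D(P_{\le a}g^h)\|_{L^\infty_tL^2_x}\lesssim mh(1+Ta^2)$. Hardy's and Bernstein's inequalities then give $\|\D(P_{\le a}g^h)\|_K\lesssim(1+T)^2mha^3$, and $ha^3=h^{0.7}$.
\end{proof}

These estimates give a small data result in $Z_\Lambda$.

\begin{cor}\label{small}
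Let $u$ be a smooth solution, $I=[t_0,t_1]$, and $\|e^{i(t-t_0)\Delta}u(t_0)\|_{Z_\Lambda(I)}\le\delta$. If $\Lambda<\infty$, assume in addition that $|I|\le1$ and that $g=\one_{r\ge\Lambda}F(u)$ satisfies
\[
\|g\|_{L^\infty(I;L^2)}\le\delta,\qquad\|\langle x\rangle g^h\|_{L^\infty(I;L^2)}\le\delta h^{0.49}\quad(0<h<|I|).
\]
If $\delta$ is below an absolute constant, then $\|u\|_{Z_\Lambda(I)}\lesssim\delta$.
\end{cor}

\begin{proof}
Let $\zeta(t)=\|u\|_{Z_\Lambda([t_0,t])}$. This function is continuous, because $u\in C^1(\R;H^1)$, and $\zeta(t_0)\le\delta$. On $[t_0,t]$ the function $g_1=\one_{r<\Lambda}F(u)$ satisfies $|g_1|\le\zeta^5r^{-5/2}$ and $\|rg_1^h\|_{L^2_tL^2_x}\lesssim\zeta^5h^{1/2}$. By \eqref{source}, \eqref{Kato} and Lemma \ref{Duhamel}(a), $\|\D g_1\|_Z\lesssim\zeta^5$. By both parts of Lemma \ref{Duhamel}, $\|\D g\|_Z\lesssim\delta$. Thus $\zeta\lesssim\delta+\zeta^5$, and a continuity argument finishes the proof.
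\end{proof}

\section{A general regularity criterion}

The main result of this section is the following proposition. No bound on the mass or the energy is assumed.

\begin{prop}\label{criterion}
Let $u$ be a smooth solution and $T>0$. Suppose that
\begin{equation}\label{G1}
c(u(0);1)\le\eps,\qquad c(u(T);1)\le\eps.
\end{equation}
\begin{enumerate}
\item[(a)] Assume that $c(u(0);\rho)\le\eps$ for all $\rho\le1$. Assume also that for each $\tau\in[1,T]$ there is $\rho\in[\tau^{1/2},2\tau^\beta]$ with $c(u(T);\rho)\le\eps$. Then
\[
|u(T,x)|\lesssim\eps r^{-1/2}\qquad\text{for }r\le1.
\]
\item[(b)] Assume that $T\ge1$, that $c(u(0);\rho)\le\eps$ for all $\rho\ge1$, and that
\begin{equation}\label{G3}
N\|e^{it\partial_r^2}P_N^-U(0)\|_{L^2(r\ge1)}\le\eps\qquad(N\ge1,\ t\ge0).
\end{equation}
Then $|u(t,x)|\lesssim\eps r^{-1/2}$ for all $t\ge1$ and all $x$.
\end{enumerate}
\end{prop}

\subsection{Mass estimate}

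\begin{lem}\label{mass}
Let $u$ be a smooth solution with $c:=c(u(t_*);R)\le\eps$. Put $\phi=P_{\le1/R}u(t_*)$ and $J=[t_*-R^2,t_*+R^2]$. Then
\[
\|u-\phi\|_{L^\infty(J;L^2)}+\|r(u-\phi)\|_{L^4(J;L^\infty(r\ge R))}\lesssim cR.
\]
In particular $\|u(t)-u(t_*)\|_2\lesssim cR$ on $J$.
\end{lem}

\begin{proof}
We use the hypothesis only through \eqref{split}. So we may assume that $R=1$ and $t_*=0$, and by symmetry we consider $t\ge0$. Put $w=u-\phi$ and $W=rw$.

\textit{Step 1.} Let $I\subset[0,1]$ be an interval on which $\|w\|_2\le m$, where $m\ge c$. We claim that if $m$ is at most a small absolute constant $m_0$, then
\begin{equation}\label{extStr}
\|W\|_{L^4(I;L^\infty(r\ge1))}\lesssim m.
\end{equation}
The function $H=(i\partial_t+\partial_r^2)W$ satisfies $|H|\lesssim r^{-4}|W|^5+r|\phi|^5+r|\Delta\phi|$. By \eqref{split}, for $a\ge\frac12$,
\[
\|H(t)\|_{L^2(r\ge a)}\lesssim m\big(1+\|W(t)\|_{L^\infty(r\ge a)}^4\big).
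\]
For $k\ge0$ let $a_k=\frac12+\frac122^{-k/2}$. Let $f_k$ be the supremum of $\|W\|_{L^4(I';L^\infty(r\ge a_k))}$ over all intervals $I'\subset I$ of length at most $2^{-k}$. Such an interval is the union of two intervals of half its length, and $2^{-k}\le100(a_k-a_{k+1})^2$. Hence Lemma \ref{oneside} gives
\[
f_k\le C_0m(1+2f_{k+1}^4)
\]
with $C_0$ absolute. Since $W$ is bounded, $f_k\le1$ for all large $k$. If $3C_0m_0\le1$, downward induction gives $f_k\le3C_0m$ for all $k$. The case $k=0$ is \eqref{extStr}.

\textit{Step 2.} Let $\chi$ be smooth, with $\chi=0$ for $r\le1$ and $\chi=1$ for $r\ge2$. Put $w_1=u-\chi\phi$. By \eqref{split}, $\|w_1-w\|_2+\|\Delta(\chi\phi)\|_2\lesssim c$. Since
\[
\Im(F(u)\overline{w_1})=|u|^4\Im(\chi\phi\,\overline{w_1}),
\]
the region $r\le1$ does not contribute to the derivative of $\|w_1\|_2^2$. Thus
\begin{align*}
\|w_1(t)\|_2&\le\|w_1(0)\|_2+\int_0^t\big(\||u|^4\chi\phi\|_2+\|\Delta(\chi\phi)\|_2\big)\,ds\\
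&\lesssim c+c\int_0^t\|W\|_{L^\infty(r\ge1)}^3\|w\|_2\,ds.
\end{align*}
As long as $\|w\|_2\le m_0$, the right side is $O(c)$ by \eqref{extStr}. Since $c\le\eps\ll m_0$, a continuity argument gives $\|w\|_2\lesssim c$ on $[0,1]$. Finally apply \eqref{extStr} with $m\sim c$.
\end{proof}

\subsection{Estimates outside a cone}
We now assume the hypotheses of Proposition \ref{criterion}. We put $t_*=T$ in case (a) and $t_*=0$ in case (b). In both cases \eqref{G3} holds, and
\begin{equation}\label{G2}
\text{for each $\tau_0\in[1,T]$ there is $\rho\in[\tau_0^{1/2},2\tau_0^\beta]$ with $c(u(t_*);\rho)\le\eps$.}
\end{equation}
For $t\in[0,T]$ we write
\[
\tau=|t-t_*|,\quad\jt=1+\tau,\quad\phi(t)=e^{i(t-t_*)\Delta}P_{\le1}u(t_*),\quad W=U-r\phi,
\]
and $J=\{t\in[0,T]:\tau\le1\}$. Then $(i\partial_t+\partial_r^2)W=G$, and $P_NW=P_NU$ for $N\ge16$. By \eqref{G1}, Lemma \ref{envelope} and Bernstein's inequality,
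\begin{equation}\label{phi}
|\phi|\lesssim\eps(1+r)^{\sigma-1/2},\qquad|\partial_r(r\phi)|\lesssim\eps,\qquad\|\Delta\phi\|_2\lesssim\eps.
\end{equation}
Also, by \eqref{G1},
\begin{equation}\label{ends}
\|P_NU(0)\|_2+\|P_NU(T)\|_2\lesssim\eps N^{\sigma-1}\qquad(N\ge1).
\end{equation}

\begin{lem}\label{cone}
For $t\in[0,T]$ and $0<y\le1$,
\begin{gather}
\|W(t)\|_2\lesssim\eps\jt^\beta,\qquad\|\delta_yW(t)\|_{L^2(r\ge5+\tau)}\lesssim\eps y^{1-\sigma}\jt^\beta,\label{cone1}\\
|u(t,x)|\lesssim\eps r^{\beta-1}\qquad\text{for }r\ge5+\tau.\label{cone2}
\end{gather}
\end{lem}

\begin{proof}
\textit{Step 1: the potential is small.} Put
\[
v(t)=\jt^{-1}\sup_{r\ge4+\tau}r|u(t,r)|^4.
\]
Consider the times with $\tau_0/2\le\tau\le\tau_0$, where $1<\tau_0\le T$, and take $\rho$ from \eqref{G2}. For the times with $\tau\le1$ take $\tau_0=\rho=1$. In each case $\tau\le\rho^2$ and $\rho\le2\tau_0^\beta\le4+\tau$. By Lemma \ref{mass}, the function $W_\rho=r(u-P_{\le1/\rho}u(t_*))$ satisfies, on these times,
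\[
\|W_\rho\|_{L^\infty_tL^2_r}+\|W_\rho\|_{L^4_tL^\infty(r\ge\rho)}\lesssim\eps\tau_0^\beta.
\]
Therefore $\|u(t)-u(t_*)\|_2\lesssim\eps\jt^\beta$. By Lemma \ref{envelope}, $\|u(t_*)-\phi(t)\|_2\lesssim\eps\jt^{(1+\sigma)/2}$. This proves the first bound in \eqref{cone1}.

For $r\ge1$ we have $|P_{\le1/\rho}u(t_*)|\lesssim\eps r^{\sigma-1/2}$. Hence
\[
v(t)\lesssim\tau_0^{-4}\|W_\rho(t)\|_{L^\infty(r\ge\rho)}^4+\eps^4\tau_0^{4\sigma-2}.
\]
The times under consideration thus contribute $O(\eps^4(\tau_0^{5\beta-4}+\tau_0^{\beta+4\sigma-1}))$ to $\int\jt^\beta v\,dt$. Both exponents are negative. Summing over $\tau_0=1$ and $\tau_0=2^{-j}T>1$, we get
\begin{equation}\label{vsmall}
\int_0^T\jt^\beta v(t)\,dt\lesssim\eps^4.
\end{equation}

\textit{Step 2: differences.} Fix $y$. By \eqref{1D} and \eqref{phi}, for $r\ge1$,
\begin{equation}\label{dG}
|\delta_yG|\lesssim\big(|u(r)|^4+|u(r+y)|^4\big)\big(|\delta_yW|+y|W|+\eps y\big).
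\end{equation}
For $4\le a\le5$ put
\[
b(a)=\sup_{0\le t\le T}\jt^{-\beta}\|\delta_yW(t)\|_{L^2(r\ge a+\tau)}.
\]
Then $b(a)\le b(4)<\infty$. On $r\ge4+\tau$ we have $|u|^4\le v\jt/r$. So $|u|^4$ is at most $v$ in $L^\infty$ and at most $v\jt^{1/2}$ in $L^2(dr)$ there. By \eqref{dG} and the first bound in \eqref{cone1},
\[
\|\delta_yG(t)\|_{L^2(r\ge a+\tau)}\lesssim v(t)\jt^\beta\big(b(a)+\eps y\big).
\]

Let $4\le a<a+d\le5$. We apply Lemma \ref{twopoint} to $Y=\delta_yW$, with $\nu=1$, $\Pi_\pm=\sum_{N\ge16}P_N^\pm$, and $a+\tau$ in place of $a$. The set $\Sigma$ is contained in $\{r\ge a+|t'-t_*|\}$. By \eqref{ends}, the norms $\|\Pi_-Y(0)\|_2$ and $\|\Pi_+Y(T)\|_2$ are $O(\eps y^{1-\sigma})$. Moreover
\[
\|P_{\le8}Y(t')\|_2+\|Y(t')\|_{H^{-1}}\lesssim y\|W(t')\|_2\lesssim\eps y\jt^\beta(1+|t-t'|)^\beta.
\]
With \eqref{vsmall}, we obtain
\[
b(a+d)\le Cd^{-10}\eps y^{1-\sigma}+C\eps^4b(a).
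\]
Hence the bounded sequence $b_j=b(4+2^{-j})$ satisfies $b_j\le C2^{10j}\eps y^{1-\sigma}+C\eps^4b_{j+1}$. As $\eps$ is small, iteration gives $b(5)=b_0\lesssim\eps y^{1-\sigma}$. This completes the proof of \eqref{cone1}.

Since $1-\sigma>\frac12$, \eqref{cone1} and Sobolev embedding on a half-line give $|W|\lesssim\eps\jt^\beta$ for $r\ge5+\tau$. With \eqref{phi}, this proves \eqref{cone2}.
\end{proof}

\begin{cor}
For $0<h<|J|$,
\begin{equation}\label{exttime}
\|u^h\|_{L^\infty(J;L^2(r\ge6))}\lesssim\eps h^{(1-\sigma)/2}.
\end{equation}
For $t\in J$, $N\ge16$ and $j=0,1$,
\begin{multline}\label{repr}
\big\|\partial_r^jP_N^-\big(U(t)-e^{it\partial_r^2}U(0)\big)\big\|_{L^2(r\ge7)}\\
+\big\|\partial_r^jP_N^+\big(U(t)-e^{i(t-T)\partial_r^2}U(T)\big)\big\|_{L^2(r\ge7)}\lesssim\eps N^{j-2+\sigma}.
\end{multline}
\end{cor}

\begin{proof}
Let $\theta\in C_c^\infty(0,1)$ have integral one, and put $W_y(r)=\int\theta(z)W(r+yz)\,dz$. By Lemma \ref{cone}, for $t\in J$ and in $L^2(r\ge6)$,
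\[
\|W-W_y\|\lesssim\eps y^{1-\sigma},\qquad\|\partial_r^2W_y\|\lesssim\eps y^{-1-\sigma},\qquad\|G\|\lesssim\eps.
\]
The equation for $W_y$ gives $\|W^h\|\lesssim\eps(y^{1-\sigma}+hy^{-1-\sigma})$. Take $y=h^{1/2}$. Since $\|\phi^h\|_2\lesssim\eps h$, \eqref{exttime} follows.

For \eqref{repr}, apply Lemma \ref{twopoint} to $Y=\delta_{1/N}W$ with $a=6$, $d=1$ and $\nu=N/16$. We define $\Pi_\pm$ by $\Pi_\pm\delta_{1/N}=N^{-j}\partial_r^jP_N^\pm$. This is possible because $|e^{i\xi/N}-1|\gtrsim1$ on the support of $P_N$. Now $\Sigma\subset\{r\ge5+|t'-t_*|\}$, and $r\gtrsim1+Ns$ on $\Sigma$, where $s=|t-t'|$. By \eqref{cone2}, $|u|^4\lesssim\eps^4r^{-9/5}$ there. So \eqref{dG} and \eqref{cone1} give
\[
\|\one_\Sigma\,\delta_{1/N}G(t')\|_2\lesssim\eps N^{\sigma-1}(1+Ns)^{-9/5}(1+s)^\beta+\eps N^{-1}(1+Ns)^{-13/10}.
\]
The integral over $t'$ is $O(\eps N^{\sigma-2})$. The last term in Lemma \ref{twopoint} is $O(\eps N^{-2})$.
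\end{proof}

\subsection{Virial estimate}

\begin{lem}\label{virial}
If $T\ge1$, then there is $t_0\in J$ with $\|u(t_0)\|_{H^1(r\le10)}\lesssim\eps$.
\end{lem}

\begin{proof}
Here $|J|=1$. By \eqref{cone1} and \eqref{phi}, $\|u(t)\|_{L^2(r\le12)}\lesssim\eps$ on $J$. By \eqref{repr}, \eqref{ends} and the smoothing estimate in \eqref{Str1},
\[
\|\partial_rP_NU\|_{L^2(J\times[7,12])}\lesssim\eps N^{\sigma-1/2}\qquad(N\ge16).
\]
This is summable. The remaining part $P_{\le8}U=P_{\le8}W+r\phi$ is controlled by \eqref{cone1} and \eqref{phi}. Together with \eqref{cone2}, we get
\begin{equation}\label{annulus}
\int_Je(t)\,dt\lesssim\eps^2,\qquad e(t):=\int_{10\le r\le12}\big(|\nabla u|^2+|u|^2+|u|^6\big)\,dx.
\end{equation}

Let $\chi\ge0$ be smooth, equal to $1$ for $r\le10$ and to $0$ for $r\ge12$. Put $A(x)=\chi x$ and $M(t)=\Im\int\overline u\,A\cdot\nabla u\,dx$. The virial identity reads
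\begin{align*}
M'(t)&=2\int\partial_jA_k\Re(\partial_ju\,\partial_k\overline u)-\frac12\int|u|^2\Delta\operatorname{div}A+\frac23\int|u|^6\operatorname{div}A\\
&\ge2\int\chi|\nabla u|^2-Ce(t).
\end{align*}
Here we used the defocusing sign. Also $|M(t)|\lesssim\eps\|\chi^{1/2}\nabla u\|_2$ on $J$. Let $\theta$ be a fixed bump function supported in the interior of $J$. Multiplying by $\theta^2$ and integrating by parts in time, we obtain from \eqref{annulus}
\[
\int\theta^2\|\chi^{1/2}\nabla u\|_2^2\,dt\lesssim\eps^2+\eps\int|\theta\theta'|\,\|\chi^{1/2}\nabla u\|_2\,dt.
\]
By the Cauchy--Schwarz inequality, the left side is $O(\eps^2)$. The lemma follows.
\end{proof}

\begin{lem}\label{future}
With $t_0$ as in Lemma \ref{virial},
\[
\big\|e^{i(t-t_0)\Delta}\big(u(t_0)-P_{\le1}u(t_*)\big)\big\|_{Z([t_0,\infty))}\lesssim\eps.
\]
\end{lem}

\begin{proof}
By Lemma \ref{mass}, $f=u(t_0)-P_{\le1}u(t_*)$ has $\|f\|_2\lesssim\eps$. So $P_{\le8}f$ is acceptable by \eqref{Zfree}. For $N\ge16$ put $Y_N=P_N^+U(t_0)=P_N^+W(t_0)$. Since $U$ is odd,
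\[
P_N^-U(t_0,r)=-Y_N(-r),\qquad rP_Nf=Y_N(r)-Y_N(-r).
\]
By \eqref{repr} and \eqref{ends}, $\|Y_N\|_{L^2(r\ge7)}\lesssim\eps N^{\sigma-1}$. By \eqref{repr} and \eqref{G3}, $\|Y_N\|_{L^2(r\le-7)}\lesssim\eps N^{-1}$.

Let $\chi$ be a smooth even cutoff, equal to $1$ on $[-9,9]$ and supported in $[-10,10]$. By Lemma \ref{virial} and \eqref{phi}, $\|\chi W(t_0)\|_{H^1(\R)}\lesssim\eps$. Also $\|W(t_0)\|_2\lesssim\eps$, and the kernel of $P_N^+$ decays rapidly. Hence $\|Y_N\|_{L^2(-7,7)}\lesssim\eps N^{-1}$.

Now write $Y_N=\widetilde P_N^+(\one_{r<7}Y_N)+\widetilde P_N^+(\one_{r\ge7}Y_N)$. The first terms, summed over $N$, give a part of $f$ of size $O(\eps)$ in $\Bi$, to which \eqref{Zfree} applies. By Lemma \ref{outgoing}, the second terms contribute at most $C\sum_{N\ge16}\eps N^{\sigma-1/2}\lesssim\eps$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{criterion}]
(b) We have $\|P_{\le1}u(0)\|_{\Bi}\lesssim\eps$. By Lemma \ref{future} and \eqref{Zfree}, the free evolution of $u(t_0)$ is $O(\eps)$ in $Z([t_0,\infty))$. Apply Corollary \ref{small} with $\Lambda=\infty$ on $[t_0,t_1]$, for every $t_1$, and recall that $t_0\le1$.

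(a) If $T\ge1$, take $t_0$ from Lemma \ref{virial} and put $\psi=P_{\le1}u(T)$. If $T<1$, take $t_0=0$ and $\psi=P_{\le1}u(0)$. In both cases $I=[t_0,T]\subset J$. The free evolution of $u(t_0)-\psi$ is $O(\eps)$ in $Z(I)$, by Lemma \ref{future} in the first case and by \eqref{Zfree} in the second. By \eqref{split}, $|e^{it\Delta}\psi|\lesssim\eps$ and $\|(e^{ih\Delta}-1)\psi\|_2\lesssim\eps h$. So the free evolution of $\psi$ is $O(\eps)$ in $Z_7(I)$, by \eqref{Kato}.

Let $g=\one_{r\ge7}F(u)$. By \eqref{cone2}, $|g|\lesssim\eps^5r^{-9/4}$ and $\langle x\rangle|g^h|\lesssim\one_{r\ge7}|u^h|$ on $I$. In view of \eqref{exttime}, and since $(1-\sigma)/2>0.49$, Corollary \ref{small} applies with $\Lambda=7$ and $\delta=C\eps$.
\end{proof}

\section{A priori estimate}

In this section we prove Proposition \ref{apriori}. Let $u$ be a smooth solution with $B$-admissible data, and let $L$ be large in terms of $B$. We put $\lambda=2^{-L}$ and assume, for some $0<T\le4^L$, that on $[0,T]$
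\begin{equation}\label{boot}
\|u(t)\|_{\Bi}\le L,\qquad|u(t,x)|\le\eta r^{-1/2}\quad\text{for }r\le\lambda.
\end{equation}
In particular $|u|\lesssim Lr^{-1/2}$ for all $r$. We shall improve both bounds.

\subsection{High frequency estimate}

\begin{lem}\label{high}
Let $h_1=2^{-700L}$. If $0<h\le\min(h_1,T)$, then $\|u^h\|_{K([0,T])}\lesssim h^{1/2}$.
\end{lem}

\begin{proof}
By (A2) and Lemma \ref{mass}, $\|u^h(0)\|_2\lesssim h^{1/2}$. Let $g=\one_{r\ge\lambda}F(u)$. By \eqref{boot} and \eqref{spacetotime},
\[
\|g\|_{L^\infty_tL^2_x}\lesssim L^52^L,\qquad\|\langle x\rangle g^h\|_{L^\infty_tL^2_x}\lesssim L^94^Lh^{1/2}.
\]
Lemma \ref{Duhamel}(b) gives $\|\D(g^h)\|_K\lesssim2^{7L}h^{0.51}\le h^{1/2}$. For $r\le\lambda$ we have $|F(u)^h|\lesssim\eta^4r^{-2}|u^h|$. By \eqref{Kato}, $\|u^h\|_K\lesssim h^{1/2}+\eta^4\|u^h\|_K$, and the last term can be absorbed.
\end{proof}

\subsection{Energy estimate}

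\begin{lem}\label{energy}
For $t\in[0,T]$ we have $\|u(t)\|_{\Bi}\le L/2$ and
\begin{equation}\label{budget}
\sum_{|k|\le2L}c(u(t);2^k)^2\le C\eps_*^2L+C_B,
\end{equation}
where $C$ is absolute.
\end{lem}

\begin{proof}
We write $\mathcal M$ for any quantity of the form $C\eps_*^2L+C_B$. Put
\[
h=h_1,\qquad N_1=h^{-1/2}=2^{350L},\qquad\phi_0=P_{\le2^{-L}}u_0,\qquad\phi_1=P_{\le N_1}u_0.
\]
By (A2) and Lemma \ref{mass},
\begin{equation}\label{twomass}
\|u(t)-\phi_0\|_2\lesssim2^L\quad(0\le t\le4^L),\qquad\|u(t)-\phi_1\|_2\lesssim h^{1/2}\quad(0\le t\le h).
\end{equation}
The part of $\phi_1-\phi_0$ with $B^{-1}\le N\le B$ is bounded by $C_B$ in $\dot H^1$. The rest, say $f$, consists of $O(L)$ dyadic pieces of size $O(\eps_*)$ in $\dot H^1$. By \eqref{radial} and Hardy's inequality, $\|f\|_6^6\lesssim\eps_*^4\|\nabla f\|_2^2$. Hence
\begin{equation}\label{dataenergy}
E(\phi_1-\phi_0)\le\mathcal M.
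\end{equation}
Our main claim is that
\begin{equation}\label{claim}
\sum_{N\le N_1}N^2\|P_N(u(t)-\phi_0)\|_2^2\le\mathcal M\qquad(0\le t\le T).
\end{equation}
If $T\le h$, this follows from \eqref{twomass} and \eqref{dataenergy}. So let $T>h$. For $0\le t\le T-h$ we denote time averages by
\[
\widetilde u(t)=\frac1h\int_t^{t+h}u(s)\,ds.
\]

\textit{Step 1: almost conservation.} We have $\partial_t\widetilde u=u^h/h$ and $i\partial_t\widetilde u+\Delta\widetilde u=\widetilde{F(u)}$. Therefore
\[
\frac d{dt}E(\widetilde u)=\frac1h\Re\int\big(F(\widetilde u)-\widetilde{F(u)}\big)\overline{u^h}\,dx.
\]
Let $u^*(x)=\sup_{0\le t\le T}|u(t,x)|$. When we expand $F(\widetilde u)$ and $\widetilde{F(u)}$ around $u(t)$, the constant and linear terms cancel. This gives
\[
\big|F(\widetilde u)-\widetilde{F(u)}\big|\lesssim\frac{(u^*)^3}h\int_0^h|u^s(t)|^2\,ds.
\]
We claim that $(u^*)^3|u^h|\lesssim r^{-2}$. For $r\le\lambda$ this follows from \eqref{boot}. By Lemma \ref{high} and Bernstein's inequality on the line,
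\[
r|u^h|\lesssim\sum_NN^{1/2}\min(h^{1/2},L/N)\lesssim Lh^{1/4}.
\]
So for $r\ge\lambda$ we get $(u^*)^3|u^h|\lesssim L^4\lambda^{-1/2}h^{1/4}r^{-2}\le r^{-2}$. Using Lemma \ref{high} again, we conclude that
\begin{equation}\label{almost}
|E(\widetilde u(t))-E(\widetilde u(0))|\lesssim h^{-2}\int_0^h\|r^{-1}u^s\|_{L^2_tL^2_x}^2\,ds\lesssim1.
\end{equation}

\textit{Step 2: the initial energy.} On $[0,h]$ the function $w=u-\phi_1$ solves
\[
i\partial_tw+\Delta w=\big(F(u)-F(\phi_1)\big)+\big(F(\phi_1)-\Delta\phi_1\big).
\]
By \eqref{boot} and \eqref{split}, the first term is $O((\eta^4r^{-2}+h^{-1})|w|)$, and the second is $O(h^{-1/2})$ in $L^2$. Thus \eqref{potential} gives $\|w\|_{K([0,h])}\lesssim h^{1/2}$. The average $\omega=h^{-1}\int_0^h|w|\,ds$ then satisfies $\|\omega\|_2\lesssim h^{1/2}$ and $\|r^{-1}\omega\|_2\lesssim1$. We average the equation over $[0,h]$ and pair it with $\widetilde w(0)$, whose modulus is at most $\omega$. This gives
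\[
\|\nabla\widetilde w(0)\|_2^2\lesssim\big(h^{-1}\|u^h(0)\|_2+h^{-1/2}\big)\|\omega\|_2+\|r^{-1}\omega\|_2^2+h^{-1}\|\omega\|_2^2\lesssim1.
\]
Put $\psi=\widetilde u-\phi_0$. Then $\psi(0)=\phi_1-\phi_0+\widetilde w(0)$, and \eqref{dataenergy} gives $E(\psi(0))\le\mathcal M$.

\textit{Step 3: removing the low frequencies.} Let
\[
Q=E(\phi_0+\psi)-E(\phi_0)-\Re\langle-\Delta\phi_0+F(\phi_0),\psi\rangle.
\]
By convexity and Taylor's formula,
\[
\tfrac12\|\nabla\psi\|_2^2\le Q\lesssim E(\psi)+\|\phi_0\|_\infty^4\|\psi\|_2^2.
\]
By \eqref{twomass}, $\|\psi(t)\|_2\lesssim2^L$. By \eqref{split}, $\|-\Delta\phi_0+F(\phi_0)\|_2\lesssim2^{-L}$ and $\|\phi_0\|_\infty^4\lesssim4^{-L}$. Hence \eqref{almost} and Step 2 give
\[
\tfrac12\|\nabla\psi(t)\|_2^2\le Q(t)\le Q(0)+C\le\mathcal M.
\]
For $t\in[0,T]$ and $t'=\min(t,T-h)$, Lemma \ref{high} gives $\|u(t)-\widetilde u(t')\|_2\lesssim N_1^{-1}$. This proves \eqref{claim}.

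\textit{Step 4: conclusion.} Let $N\ge N_1$. By \eqref{boot} and \eqref{source}, $\|P_NF(u)\|_2\lesssim N+L^52^L\lesssim N$. If $t\ge N^{-2}$, then \eqref{timetospace} at time $t-N^{-2}$ and Lemma \ref{high} give $N\|P_Nu(t)\|_2\lesssim1$. If $t\le N^{-2}$, the same bound follows from Lemma \ref{mass}.

Since $\|\phi_0\|_{\Bi}\le\eps_*$, \eqref{claim} now gives $\|u(t)\|_{\Bi}^2\le\mathcal M\le L^2/4$. It also gives
\[
\sum_{2^{-3L}\le N\le2^{3L}}N^2\|P_Nu(t)\|_2^2\le\mathcal M.
\]
The other frequencies contribute $O(L^22^{-2\sigma L})$ to the left side of \eqref{budget}. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{apriori}]
Assume \eqref{boot} on $[0,T]$, and let
\[
\mathcal E=\{k\in\mathbb Z:|k|\le2L,\ c(u(T);2^k)>\eps\}.
\]
By \eqref{budget}, $\#\mathcal E\le C(\eps_*/\eps)^2L+C_B\eps^{-2}$. We fix the absolute constant $\eps_*$ so small that $C(\eps_*/\eps)^2\le\frac1{200}$. Then $\#\mathcal E\le L/100$ for large $L$.

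\textit{Step 1: a good small scale.} Call an integer $k\in[-L/2,-L/4]$ exceptional if
\[
\#\big(\mathcal E\cap[k,k+j]\big)\ge\frac{j+1}{20}\qquad\text{for some integer }j\ge0.
\]
Selecting such intervals greedily from the left, we cover the exceptional integers by disjoint ones. So there are at most $20\,\#\mathcal E\le L/5$ exceptional integers, and we can pick $k\in[-L/2,-L/4]$ that is not exceptional. In particular $k\notin\mathcal E$.

Let $R=2^k$, $1\le\tau\le T/R^2$ and $\ell=\frac12\log_2\tau$. Note that $\ell\le3L/2$. The interval $[\ell,\frac{11}{10}\ell+1]$ contains at least
\[
\max\Big(1,\frac\ell{10}\Big)\ge\frac1{20}\Big(\frac{11}{10}\ell+2\Big)
\]
integers $i$, and each of them has $|k+i|\le2L$. As $k$ is not exceptional, one of them has $k+i\notin\mathcal E$. Then $\rho=2^i$ lies in $[\tau^{1/2},2\tau^\beta]$, and $c(u(T);R\rho)\le\eps$.

Moreover $R\le B^{-1}$, so $c(u_0;R')\le\eps_*$ for all $R'\le R$. After the rescaling \eqref{scaling}, Proposition \ref{criterion}(a) applies. It gives
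\[
|u(T,x)|\le C\eps r^{-1/2}\le\tfrac12\eta r^{-1/2}\qquad\text{for }r\le R,
\]
and in particular for $r\le\lambda$.

\textit{Step 2: closing the bootstrap.} By Step 1 and Lemma \ref{energy}, if \eqref{boot} holds on $[0,T]$, then it holds at time $T$ with $L/2$ and $\eta/2$ on the right sides. The same improved bounds hold at time $0$, by (A1), (A2) and \eqref{radial}. Since $u$ is continuous in $\dot H^1$, \eqref{boot} holds on $[0,4^L]$. This proves (H1), and (H2) for $t\le4^L$, $r\le2^{-L}$.

\textit{Step 3: a good large scale.} Take $T=4^L$, choose an integer $k\in[L/2,L]$ outside $\mathcal E$, and let $R=2^k$. Then $R\ge B$ and $R^2\le T$. By (A2) and (A3), Proposition \ref{criterion}(b) applies after rescaling by $R$. It gives $|u(t,x)|\le C\eps r^{-1/2}\le\eta r^{-1/2}$ for all $t\ge R^2$. This completes the proof of (H2), and with it the proof of Theorem \ref{main}.
\end{proof}

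\end{document}
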